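**Hamiltonian systems**

Claude

*Autonomous unpublished manuscript*

**Celestial mechanics**

# The smooth non-integrability of the $N$-body problem

**Abstract.** We consider the Newtonian $N$-body problem in the plane and in space. We prove that, on a set of positive measure, every first integral of class $C^2$ is dependent on the energy and the angular momentum. This holds for all positive masses if $N\ge4$, and for generic masses if $N=3$.

## 1. Introduction

The $N$-body problem describes $N$ point masses moving in $\mathbb R^d$, $d=2$ or $3$, under Newtonian attraction. Once the centre of mass is fixed, the known first integrals are the energy $H$ and the angular momentum $\mathbf C$. The question whether there are others depends on the class of functions admitted.

Bruns [8] excluded algebraic integrals. Poincaré [21] excluded integrals which are analytic in a small mass as well as in the phase variables. His argument rests on the destruction of resonant tori and gives no information when the masses are fixed (see [15]). Tsygvintsev [23] used the method of Ziglin [25] to prove that the planar three-body problem has no complete set of meromorphic integrals near the parabolic Lagrangian solution; see also [7, 24]. With the theory of Morales-Ruiz and Ramis [19], meromorphic non-integrability was extended to the planar $N$-body problem by Combot [10], and to its levels other than $H=\mathbf C=0$ by Maciejewski, Przybylska and Combot [17]. In the real domain, symbolic dynamics was constructed in [18, 13].

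These results do not reach Liouville integrability in its usual sense, where the integrals are smooth and independent almost everywhere. The difference matters: at high energy the $n$-centre problem has positive topological entropy and is analytically non-integrable, yet it is smoothly integrable [14]. To exclude smooth integrals one needs an obstruction carried by a set of positive measure.

This paper provides such an obstruction. *We construct invariant tori, filling a set of positive measure, on which the differential of every $C^2$ first integral is a linear combination of those of $H$ and $\mathbf C$.* The integral need only be defined near one torus. For $N\ge4$ the masses are arbitrary. For $N=3$ they need not be small, but we must exclude countably many values of $m_3/m_2$ and, for each remaining value, countably many values of $m_1/m_2$.

We return to Poincaré's resonant tori. The difficulty is that perturbation theory detects the destruction of a resonance only below a threshold which depends on that resonance. We show that destruction propagates along the resonant surface, by quasi-analyticity in the frequency. For $N\ge4$ we then find enough resonant surfaces which run into a perturbative region of the phase space with the masses unchanged.

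Several ingredients come from elsewhere. The parametrization of tori adapts the paradifferential method of Alazard and Shao [2], and the frame of [16], to resonant frequencies. Quasi-analyticity in the frequency was proved for KAM curves by Carminati, Marmi and Sauzin [9]. Dichotomies in an external parameter are known for tori of periodic points [3, 12]. KAM tori for arbitrary masses were obtained by Féjoz [11] for three bodies in the plane, and for all $N$ by Qin and Li [22], who also proceed by splitting a mass.

Section 2 introduces coordinates. Section 3 parametrizes resonant tori and relates them to first integrals. Section 4 proves the propagation property. Sections 5 and 6 treat $N\ge4$ and $N=3$. Section 7 contains the main results (Theorems 7.1 and 7.2), and Section 8 comments on their scope.

## 2. The reduction of the problem

Let $\mathcal M$ be the collision-free phase space with the centre of mass at rest at the origin. We regard $\mathbb R^2$ as the horizontal plane of $\mathbb R^3$.

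**Definition 2.1** A first integral $F$, of class $C^2$ on an open subset of $\mathcal M$, is *classical at a point* if $dF$ is there a linear combination of $dH$ and the differentials of the components of $\mathbf C$.

For $d=2$ put $\mathcal M'=\mathcal M$. For $d=3$ let $\mathcal M'$ be the invariant symplectic submanifold on which $\mathbf C$ is nonzero and points vertically upwards. Then $\dim\mathcal M'=2n$, with $n=2N-2$ or $n=3N-4$.

We obtain our systems from a *parent* system by replacing one or two of its bodies with binaries of the same total mass and centre of mass. For the $j$-th binary let $\bar m_j$ be the reduced mass and $\mathbf r_j$ the relative position, with horizontal part $\xi_j\in\mathbb C$ and height $z_j$. Let $a_j,e_j,\iota_j,n_j$ be its semi-major axis, eccentricity, inclination and mean motion. The mean longitude $\lambda$ and the longitudes $\varpi,\Omega$ of pericentre and node are conjugate to $L,-\Gamma,-Z$, where
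$$L=\bar m\,na^2,\qquad \Gamma=L\big(1-\sqrt{1-e^2}\big),\qquad Z=(L-\Gamma)(1-\cos\iota).$$
Poincaré's variables $\zeta=\sqrt\Gamma\,\mathrm e^{i\varpi}$, $\eta=\sqrt Z\,\mathrm e^{i\Omega}$ are regular at horizontal circular orbits. If $d=2$, everything involving $\iota,\Omega,Z,\eta$ is omitted.

With $H_0$ the Hamiltonian of the parent and $h_j$ the Kepler energies,
$$H=H_0+\sum h_j(L_j)+V,\qquad V=\sum V_j+V_{12}, \tag{2.1}$$
$$V_j=-\tfrac12\bar m_j(\mathbf r_j\cdot\nabla)^2U_j+O(|\mathbf r_j|^3),\qquad V_{12}=-\tfrac14\bar m_1\bar m_2(\mathbf r_1\cdot\nabla)^2(\mathbf r_2\cdot\nabla)^2|R|^{-1}+O(|\mathbf r|^5). \tag{2.2}$$
Here $V_j$ involves only the parent and the $j$-th binary, $U_j$ is the force function of the other parent bodies, and $R$ joins the centres of the two binaries.

We shall have $L_j\asymp\varepsilon\ll1$, so that $a_j\asymp\varepsilon^2$ and $n_j\asymp\varepsilon^{-3}$. Distances are measured in the *normalized variables*: those of the parent, and $\lambda_j$, $L_j/\varepsilon$, $\zeta_j/\sqrt\varepsilon$, $\eta_j/\sqrt\varepsilon$.

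**Proposition 2.2** *Let $d=3$, and let the parent stay near a compact subset of its own manifold $\mathcal M_0'$. Then a point of $\mathcal M_0'$ and the Poincaré variables serve as canonical coordinates on $\mathcal M'$. In them (2.1) holds with $V$ composed with an analytic map $O(\varepsilon)$-close to the identity. This map fixes horizontal states. It commutes with the flow of $H_0$, the translations of the $\lambda_j$, the rotations about the vertical and the reflection in the horizontal plane.*

*Proof.* On $\mathcal M'$ the horizontal part of the parent's angular momentum $\mathbf C_0$ is opposite to that of the binaries. So the parent is a point of $\mathcal M_0'$ tilted by an angle $\iota_0=O(\varepsilon)$ about a horizontal axis, of longitude $\Omega_0$. The tilt adds to the Liouville form the analytic form $\varsigma=|\mathbf C_0|(\cos\iota_0-1)\,d\Omega_0=O(\varepsilon^2)$.

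We remove $d\varsigma$ by Moser's path method. The symplectic form of the binaries has size $\varepsilon$, so Moser's vector field is $O(\varepsilon)$. The form $\varsigma$ has the stated symmetries and vanishes at horizontal states. It involves only $|\mathbf C_0|$ and the angular momenta of the binaries, which commute with $H_0$ and the $L_j$. Hence Moser's field preserves $H_0$ and the $L_j$, and commutes with their flows. $\Box$

The mean of $|\mathbf r|^2-3z^2$ over $\lambda$ is
$$\tfrac12a^2\big[2+3e^2-3\sin^2\iota\,\big(1-e^2+5e^2\sin^2(\varpi-\Omega)\big)\big].$$
It is rotation invariant, and the linear frequency of $\varpi-\Omega$ is nonzero. Birkhoff normalization in $\zeta,\eta$ therefore brings it, up to any prescribed order, to $\frac12a^2\mathcal K(\Gamma/L,Z/L)$, where
$$\mathcal K(u,v)=2+6u-6v-3u^2-24uv+3v^2+\cdots. \tag{2.3}$$
The normalizing map commutes with rotations and with translations of $\lambda$, and is tangent to the identity at $\zeta=\eta=0$.

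Put $\ell=\lambda-\varpi$, and let $e\to0$ with $t=\frac12e\,\mathrm e^{i\ell}$ fixed. This limit selects the terms of lowest degree in $e$. For $\iota=0$, Kepler's equation gives
$$|\mathbf r|\to a(1-\Theta),\qquad \xi\,\mathrm e^{-i\lambda}\to a\,\mathrm e^{\Theta},\qquad \Theta=t\,\mathrm e^{\Theta}=\sum_{q\ge1}\frac{q^{q-1}}{q!}t^q. \tag{2.4}$$

**Lemma 2.3** *a) The Hessian of $\mathcal K$ at $0$ is invertible. So is the Hessian of $G^{-3}\sum c_j\mathcal K(u_j,v_j)$ in $(G,u_j,v_j)$ at $u_j=v_j=0$, if $G,c_j>0$.*

*b) Let $q\ge2$. The Fourier coefficients of $|\mathbf r|^2-3z^2$ at $q\ell$ and at $q\ell+2\varpi-2\Omega$, and that of $\xi^2$ at $q\ell+2\varpi$, begin with nonzero multiples of $a^2e^q$, $a^2e^{q-2}\iota^2$ and $a^2e^{q-2}$ respectively. This remains true after the normalization (2.3).*

*Proof.* a) The first determinant is $-6$ in the plane and $-612$ in space. The Schur complement of the second Hessian is $G^{-5}\sum c_j$ times $12\mathcal K-9\nabla\mathcal K^T(\mathcal K'')^{-1}\nabla\mathcal K$. This number is $78$ in the plane and $-24/17$ in space.

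b) The coefficient of $t^q$ in $(1-\Theta)^2$ is $-2q^{q-2}/q!$, and all coefficients of $\mathrm e^{2\Theta}$ are positive. Moreover $z=\sin\iota\;\mathrm{Im}(\xi^0\mathrm e^{-i\Omega})$, where $\xi^0$ is the value of $\xi$ at $\iota=0$. This gives the three terms. Rotational symmetry allows no term of lower degree with the factor $\mathrm e^{iq\lambda}$, so the normalization does not change them. $\Box$

## 3. A parametrization of the resonant tori

Let $H=h(y)+f(x,y)$, $x\in\mathbb T^n$, be real analytic, possibly depending on a parameter $\mu$. We write $|\cdot|$ for supremum norms of functions.

**Definition 3.1** $H$ satisfies *condition* (A) at a real point $(I_1,\mu_1)$, with constant $\kappa$, if $h,f$ are holomorphic for $|y-I_1|,|\mu-\mu_1|,|\mathrm{Im}\,x|<1/\kappa$, and there
$$|h|\le\kappa,\qquad |(h'')^{-1}|\le\kappa,\qquad |f|\le\kappa^{-c_0}.$$
The *cell* at this point is the set of real $(\omega,\mu)$ with $|\omega-\nabla h(I_1,\mu_1)|\le\kappa^{-10}$ and $|\mu-\mu_1|\le\kappa^{-10}$.

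The exponent $c_0$ is fixed, and $c_0,\kappa$ are large in terms of $n$. We write $A\lesssim B$ for $A\le\kappa^cB$, where $c$ depends only on $n$ and not on $c_0$. By Cauchy's estimates, $\nabla h(I)=\omega$ has a holomorphic solution $I(\omega,\mu)$ near $I_1$ on the complex cell of ten times the radius.

Let $k\in\mathbb Z^n$ be zero or primitive, and put $\tau=n+(n+2)^2$. We call $\omega$ *$k$-admissible* if
$$k\cdot\omega=0,\qquad |l\cdot\omega|\ge\kappa^{-25}|l|^{-\tau}\quad\text{for }l\in\mathbb Z^n\setminus\mathbb Zk. \tag{3.1}$$
Let $\partial_\omega=\omega\cdot\partial_\theta$, and let $\Pi$ be the projection on the Fourier modes in $\mathbb Zk$. It is an average over translations.

We use the Hölder–Zygmund norms $\|\cdot\|_t$, $t\in\mathbb R$. Put $\tau'=\tau+n$ and fix a non-integer $s>4\tau'+10$. On $\ker\Pi$ we have $\|\partial_\omega^{-1}g\|_{t-\tau'}\lesssim\|g\|_t$. Let $T_a$ be Bony's paraproduct, normalized so that $T_a=a$ for constant $a$. For $r>m>0$ one has [6, 4, 2]
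$$\begin{gathered}\|T_au\|_t\le C|a|\,\|u\|_t,\qquad \|T_au\|_{t-m}\le C\|a\|_{-m}\|u\|_t,\\ \|(T_aT_b-T_{ab})u\|_{t+r}\le C\|a\|_r\|b\|_r\|u\|_t,\qquad \|au-T_au\|_{r-m}\le C\|a\|_r\|u\|_{-m}.\end{gathered} \tag{3.2}$$
Further, if $G$ is smooth and $\|u\|_s\le1$, then $\|G(\theta,u)-T_{G_u(\theta,u)}u\|_{2s-1}$ is bounded by a constant times a norm of $G$ of fixed finite order.

Let $X=(H_y,-H_x)$. To a map $\Phi(\theta)=(\theta,I(\omega))+u(\theta)$ we attach the error $E=X(\Phi)-\partial_\omega\Phi$ and the matrices
$$P=1+Du_x,\quad Q=Du_y,\quad \Lambda=P^TQ-Q^TP,\quad S=P^{-1}H_{yy}(\Phi)P^{-T},\quad B=DX(\Phi),$$
$$M=\begin{pmatrix}P&0\\Q&P^{-T}\end{pmatrix},\qquad \hat S=\begin{pmatrix}0&S\\0&0\end{pmatrix}.$$
From $DE=B\,D\Phi-\partial_\omega D\Phi$ one obtains
$$BM-\partial_\omega M=M\hat S+W,\qquad W=\begin{pmatrix}DE_x&0\\DE_y&-P^{-T}\big(\Lambda S+(DE_x)^TP^{-T}\big)\end{pmatrix}. \tag{3.3}$$

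The next lemma produces a candidate torus whether or not an invariant one exists.

**Lemma 3.2** *Let $(\omega,\mu)$ lie in the complex cell and satisfy (3.1) with $\kappa^{-26}$ in place of $\kappa^{-25}$. There is a map $u=u_{\omega,k}$ with the following properties.*

*a) $\|u\|_s\lesssim|f|$. It is real for real $(\omega,\mu)$ and does not depend on the cell. It is continuous in $(\omega,\mu)$, and holomorphic along every complex disc of such points.*

*b) $\|u_{\omega,k}-u_{\omega_0,0}\|_s\lesssim|f|\,(|\omega-\omega_0|+|k|^{-2})$, the last term being omitted if $k=0$.*

*c) If $k=0$, then $E=0$ and $\Lambda=0$. If $k\ne0$, put $\hat k=k/|k|$. There are a number $\rho\ge0$, a scalar function $\psi_0=\Pi\psi_0$ and a vector function $v=\Pi v\perp k$ such that*
$$\|E-\psi_0M(0,\hat k)\|_{C^1}+|\Lambda-(v\hat k^T-\hat kv^T)|\lesssim\rho,\qquad \rho\le|k|^{-4}(|\psi_0|+|v|). \tag{3.4}$$

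*Proof.* a) Write $u=T_Mw$; the operator $T_M$ is close to the identity. By (3.3),
$$E=T_M(T_{\hat S}w-\partial_\omega w)+T_Ww+\mathcal R,$$
$$\mathcal R=X(\Phi)-(\omega,0)-T_Bu+(T_BT_M-T_{BM})w+(T_{M\hat S}-T_MT_{\hat S})w.$$
On a ball $\|u\|_s\le\kappa^{-c}$, $|f|\le1$, the remainder $\mathcal R$ is holomorphic in $(u,f)$, and $\|\mathcal R\|_{2s-1}\lesssim1$. For $f=0$ it vanishes to second order at $u=0$, where $B,M,\hat S$ are constant. Hence $\|\mathcal R\|_{2s-1}\lesssim|f|+\|u\|_s^2$.

Given $u$, put $g=T_M^{-1}\mathcal R$ and solve for $w',\psi$ the linear system
$$\partial_\omega w_x'-T_Sw_y'=g_x,\qquad \partial_\omega w_y'=g_y-\psi,\qquad \Pi w_x'=0,\qquad \Pi\psi=\psi. \tag{3.5}$$
The second equation determines $\psi$ and $(1-\Pi)w'_y$. The projection of the first determines $\Pi w'_y$, since $T_S$ is close to the invertible matrix $h''(I)$. Then $w'_x$ follows. At most $2\tau'$ derivatives are lost.

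Thus $u\mapsto u'=T_Mw'$ is holomorphic, with $\|u'\|_s\lesssim|f|+\|u\|_s^2$. By Cauchy's estimates it contracts a ball of radius $\kappa^{-c}$, for suitable $c$. We take $u$ to be its fixed point; the map itself does not involve $\kappa$. As derivatives are left over, $\partial_\omega^{-1}$ is a uniform limit of its Fourier truncations in the operator norms used. This gives continuity and holomorphy.

b) Let $w_0$ correspond to $u_0=u_{\omega_0,0}$. Then $\|w_0\|_{2s-1-2\tau'}\lesssim|f|$. Since $w_{0,x}$ has zero mean, $\|\Pi w_{0,x}\|_s\lesssim|f||k|^{-2}$. The function $w_0-(\Pi w_{0,x},0)$ solves (3.5) for $(u_0,\omega,k)$ up to an error $\lesssim|f||\omega-\omega_0|$ in the norm $\|\cdot\|_{s+2\tau'}$. So $u_0$ is a fixed point of the contraction up to the asserted error, and b) follows.

c) At the fixed point, $E=T_M(0,\psi)+T_Ww$. Put $E'=E-M(0,\psi)$ and $\rho=\|E'\|_{s-5}$. By (3.2) and (3.3),
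$$\rho\lesssim|f|\,\big(\rho+\|\psi\|_{-4}+\|\Lambda\|_{-4}\big). \tag{3.6}$$
Let $\vartheta=P^Tu_y$, so that $\Lambda=D\vartheta-(D\vartheta)^T$, and let $\mathcal E=P^TE'_y-Q^TE'_x$. Computing $P^TE_y-Q^TE_x$ from the definition of $E$ gives
$$\psi+\mathcal E=-\partial_\omega\vartheta+\nabla(\omega\cdot\vartheta-H\circ\Phi).$$
Applying $\Pi$, we get $\psi=\psi_0\hat k-\Pi\mathcal E$, where $\psi_0$ has zero mean. Applying $1-\Pi$ and taking the curl, we get $|(1-\Pi)\Lambda|\lesssim\rho$. Finally $\Pi\Lambda$ is the curl of $\Pi\vartheta$, so it equals $v\hat k^T-\hat kv^T$, with $v\perp k$ of zero mean.

The spectra of $\psi_0$ and $v$ lie in $|l|\ge|k|$, so $\|\psi_0\|_{-4}+\|v\|_{-4}\le C|k|^{-4}(|\psi_0|+|v|)$. Now (3.6) gives (3.4). If $k=0$, the terms $\psi_0,v$ are absent and $\rho=0$. $\Box$

We call a real $k$-admissible frequency *intact* if $E=0$. Let $\mathcal W$ be the set of real $\omega_0$ within $\frac14\kappa^{-10}$ of the centre of the cell such that $|l\cdot\omega_0|\ge\kappa^{-11}|l|^{-n}$ for all $l\ne0$. It has positive measure. By c), each $\omega_0\in\mathcal W$ gives an invariant Lagrangian torus $\mathcal T(\omega_0)$. By b), the map $(\theta,\omega_0)\mapsto\Phi(\theta)$ is bi-Lipschitz. So the tori corresponding to almost all of $\mathcal W$ fill a set of positive measure.

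Let $\pi_k$ denote the orthogonal projection on $k^\perp$.

**Lemma 3.3** *Let $F$ be a $C^2$ first integral near $\mathcal T(\omega_0)$, $\omega_0\in\mathcal W$.*

*a) Its Hamiltonian vector field is tangent to this torus, and equals a constant vector $\beta_F$ in the coordinates $\theta$.*

*b) Let $k$ run through a sequence of primitive vectors such that $|k|\to\infty$, $k\cdot\omega_0\to0$, $\inf|k\cdot\beta_F|>0$, and $\pi_k\omega_0$ is $k$-admissible. Then $\pi_k\omega_0$ is intact for large $k$.*

*Proof.* For any $\Phi$ as above put $\varphi=F\circ\Phi$ and $\beta=P^{-1}F_y(\Phi)$. Then $P^T(F_x+Q\beta)=\nabla\varphi+\Lambda\beta$. The identity $\{F,H\}=0$ and its derivative in $y$ give
$$\partial_\omega\varphi=-\nabla F\cdot E,\qquad \partial_\omega\beta=-S(\nabla\varphi+\Lambda\beta)+P^{-1}(DE_x\,\beta-DF_y\,E). \tag{3.7}$$

a) Here $E=0$ and $\Lambda=0$. So $\varphi$ and $\beta$ are constant, and $(F_y,-F_x)=D\Phi\,\beta$.

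b) Take $\omega=\pi_k\omega_0$ and $u=u_{\omega,k}$. Constants may now depend on $F$ and $\kappa$, but not on $k$. The function $\beta$ is bounded in $C^1$. By Lemma 3.2 b), $|\beta-\beta_F|=o(1/|k|)$, whereas $|\hat k\cdot\beta_F|\ge c/|k|$.

Apply $\Pi$ to the first equation (3.7). By (3.4), the function $\psi_0\,\Pi(\hat k\cdot\beta)$ is $O(\rho)$ in $C^1$. Hence
$$\|\psi_0\|_{C^1}+\|E\|_{C^1}\le C|k|^2\rho.$$
Write $(1-\Pi)S=\partial_\omega Y$, with $Y$ bounded. Then $\Pi(\partial_\omega Y\,\nabla\varphi)=-\Pi(Y\nabla\partial_\omega\varphi)=O(|k|^2\rho)$. So the projection of the second equation (3.7) gives
$$(\Pi S)\big(\nabla\Pi\varphi+(\hat k\cdot\beta_F)v-(v\cdot\beta_F)\hat k\big)=O(|k|^2\rho)+o(|v|/|k|).$$
Multiply by $(\Pi S)^{-1}$ and project on $k^\perp$. Since $\nabla\Pi\varphi$ is parallel to $k$, we find $|v|\le C|k|^3\rho$. By (3.4), $\rho\le C\rho/|k|$. For large $k$ this forces $\rho=0$, and so $E=0$. $\Box$

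The following quantitative form of Poincaré's argument will show that some frequencies are not intact. It allows a change of coordinates, since $\Phi$ is not assumed close to a flat torus.

**Lemma 3.4** *Let $\Phi=(\theta+u_x(\theta),y(\theta))$ be a real solution of $E=0$, where $\omega$ is $k$-admissible, $k\neq0$, and $\|D\Phi\|_{s-1}\lesssim1$. Suppose (A) holds with constant $\kappa$ at all values of $y$, and let $|f|$ be the supremum over the corresponding domains. Then at some value $I$ of $y$ the $k$-th Fourier coefficient of $f$ satisfies $|f_k(I)|\lesssim|f|^2$.*

*Proof.* We may assume $|f|$ smaller than any required fixed power of $1/\kappa$. From $\partial_\omega y=-f_x(\Phi)$ we get $\|(1-\Pi)y\|_{s-\tau'}\lesssim|f|$. The equation for $u_x$ then gives
$$|\nabla h(\Pi y)-\omega|\lesssim|f|,\qquad |(1-\Pi)u_x|\lesssim|f|.$$
By local invertibility of $\nabla h$ and connectedness of the torus, $|y-I|\lesssim|f|$ for $I=y(0)$. Therefore $\Pi(f_x\circ\Phi)$, which is zero, differs from $(\Pi f_x)(\theta+\Pi u_x,I)$ by $\lesssim|f|^2$. The map $\theta\mapsto\theta+\Pi u_x$ has degree one and is onto. Hence $|\Pi f_x(\cdot,I)|\lesssim|f|^2$. $\Box$

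## 4. Propagation along a resonance

**Lemma 4.1** *Fix a cell, a primitive $k$ and $\mu$. If the intact frequencies have positive measure in $k^\perp$, then all $k$-admissible frequencies of the cell are intact. If this happens for uncountably many $\mu$, it happens for all $\mu$ in the cell.*

*Proof.* Put $\varrho=\kappa^{-10}$ and let $\omega$ be admissible. By polar coordinates there is a real unit vector $\mathbf v\perp k$ such that $\omega+t\mathbf v$ is intact for a set of $t$ of positive length. Let $Y$ be the compact set of real $t$ for which $\omega+t\mathbf v$ is admissible and in the cell. It contains $0$ and has diameter at most $2\varrho$. Hence
$$\Delta=\{z\in\mathbb C:\ \mathrm{dist}(\mathrm{Re}\,z,Y)<\mathrm{Im}\,z<3\varrho\}$$
is a Jordan domain with rectifiable boundary, and $Y\subset\partial\Delta$.

If $z\in\bar\Delta$ and $t\in Y$ is nearest to $\mathrm{Re}\,z$, then $|l\cdot(\omega+t\mathbf v)|\le\sqrt2\,|l\cdot(\omega+z\mathbf v)|$ for every $l$. So Lemma 3.2 applies to $\omega+z\mathbf v$. For each $\theta$, the error $E(\theta)$ is holomorphic in $\Delta$, continuous on $\bar\Delta$, and zero on a boundary set of positive length. By the Riesz–Privalov uniqueness theorem it vanishes identically, in particular at $z=0$.

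The last assertion follows from holomorphy in $\mu$. $\Box$

Fix an *initial cell*, with constant $\kappa$.

**Definition 4.2** A primitive vector $k$ is *fragile* if there is a path $(I(t),\mu(t))$, $0\le t\le1$, in the surface $k\cdot\nabla h=0$, with three properties:

- it starts at $\mu=\mu_1$, at a frequency within $\frac12\kappa^{-10}$ of the centre of the initial cell;
- (A) holds along it with a continuous constant $\kappa(t)\ge\kappa/2$, where $\kappa(0)\le2\kappa$;
- the cell at its end contains no intact frequency.

**Proposition 4.3** *For all $\mu$ in the initial cell outside a countable set, and for almost every $\omega_0\in\mathcal W$, the following holds. If $F$ is a $C^2$ first integral near $\mathcal T(\omega_0)$, and $k$ runs through fragile vectors with $|k|\to\infty$ and $k\cdot\omega_0\to0$, then $k\cdot\beta_F\to0$. If $H$ has no parameter, the condition on $\mu$ is void.*

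*Proof.* Let $\omega_0\in\mathcal W$, $|k\cdot\omega_0|\le1$, with $|k|$ large, and let $l\notin\mathbb Zk$. If $|l|^{n+2}\le|k|$, then
$$|l\cdot\pi_k\omega_0|\ge|l\cdot\omega_0|-|l|/|k|\ge\tfrac12\kappa^{-11}|l|^{-n}. \tag{4.1}$$
For all $l\notin\mathbb Zk$ we have $|\pi_kl|\ge1/|k|$. Since $|\omega_0|\le C\kappa^2$, these two facts give
$$|\pi_kl|\ge\kappa^{-14}|l|^{-n-2}\qquad(l\notin\mathbb Zk). \tag{4.2}$$

For given $k$, consider the $\omega_0$ such that $\pi_k\omega_0$ violates (3.1) for some $l$ with $|l|^{n+2}>|k|$. Their measure is at most $C|k|\sum|l|^{-\tau}\le C|k|^{-n-1}$, the sum being over these $l$. This is summable in $k$. By the Borel–Cantelli lemma and (4.1), for almost every $\omega_0$ the frequency $\pi_k\omega_0$ is $k$-admissible for all large $k$ with $|k\cdot\omega_0|\le1$.

Next let $k$ be fragile and satisfy (4.2). In a cell on its path, with constant $\kappa'$, the strips of $k^\perp$ excluded by (3.1) have total width $O(\kappa'^{-11})$. This is much less than the radius $\kappa'^{-10}$. So the initial cell is joined to the last one by a finite chain of cells, in which neighbours share an interval of $\mu$ and a set of admissible frequencies of positive measure.

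Suppose the intact frequencies of the initial cell had positive measure for uncountably many $\mu$, or simply positive measure if there is no parameter. Lemma 4.1 would carry this property along the chain to the last cell, which is impossible. Thus, outside a countable set of $\mu$, they form a null set for every such $k$. Almost every $\omega_0$ avoids the preimages of these null sets under the maps $\pi_k$.

For such $\omega_0$ and large $k$ in the given sequence, $\pi_k\omega_0$ is admissible but not intact. Lemma 3.3 b), applied to subsequences, finishes the proof. $\Box$

## 5. The resonances of two close binaries

Consider a parent system with two marked bodies, and let $R$ be their relative position.

**Definition 5.1** For two bodies, a *parent torus* is a horizontal Kepler torus with $0<e<1$, with Delaunay actions $L_0,G_0$. For more bodies, it is an analytic Lagrangian invariant torus in $\mathcal M'_0$, with Diophantine frequency and nondegenerate twist in Kolmogorov's sense, such that:

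(i) all segments joining two bodies make an angle less than $1/10$ with the horizontal;

(ii) the Fourier spectrum of $R$ spans the whole space of frequencies.

The Kepler torus also satisfies (i) and (ii). Near a parent torus, Birkhoff normalization gives for each $K$ canonical coordinates $(\theta,J)$ with $H_0=h_0(J)+O(|J|^{K+3})$. The coordinates for different $K$ agree on the torus $J=0$. In the Kepler case we use Delaunay variables.

Put $\varepsilon=L_1$ and $\delta=\varepsilon^\alpha$. We write $O_*(\varepsilon^m)$ for $O(\varepsilon^m\delta^{-c})$ with an absolute exponent $c$; multiplicative constants may depend on $K$. We fix $\alpha>0$ so small that $O_*(\varepsilon)=O(\delta^4)$ in the estimates below. Let $\gamma$ be the vector of the numbers $\Gamma_j/(L_j\delta^2)$ and $Z_j/(L_j\delta^2)$. We work in the region
$$\varepsilon<\varepsilon_0,\qquad |J|<\delta^3,\qquad \gamma\in\mathcal B,\qquad \nu=n_1/n_2\in\mathcal I, \tag{5.1}$$
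where $\mathcal B$ is a ball of vectors with components in $(1,2)$. Thus $e_j,\iota_j\asymp\delta$.

**Lemma 5.2** *Let $K$ be given. In each of the following cases, any prescribed ball contains a ball $\mathcal B$ for which the conclusion below holds:*

*a) one binary, with no condition on $\nu$;*

*b) two binaries, with $\mathcal I$ a suitable fixed subinterval of $(1,2)$;*

*c) two binaries, with $K=p+q$ for coprime $p,q$, $1<p/q<2$, and $\mathcal I=\{|\nu-p/q|<\delta^3\}$.*

*For small $\varepsilon_0$, an analytic canonical change of variables on (5.1) gives $H=h+f$ with $|f|=O(\delta^K)$. The other requirements of (A) hold with $\kappa=\varepsilon^{-5}$. In case c), the terms of $f$ with the factor $\mathrm e^{i(q\lambda_1-p\lambda_2)}$ agree, up to $O_*(\varepsilon^9)\delta^K$, with those of the leading part of $V_{12}$ in (2.2), expressed in the variables of (2.3).*

*Proof.* We make finitely many Lie transformations. Their generating functions $\chi$ are given by formulas valid on the whole region. We estimate them near each real point, shrinking the complex domains by fixed fractions. In the first three steps we use two domains:
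$$|\zeta_j|,|\eta_j|<c\sqrt\varepsilon,\ \ |\mathrm{Im}\,\lambda_j|<1;\qquad\qquad |\zeta_j|,|\eta_j|<C\delta\sqrt\varepsilon,\ \ |\mathrm{Im}\,\lambda_j|<\log(c/\delta).$$
Kepler motion is a convergent series in $e\,\mathrm e^{\pm i\ell}$, multiplied by $\mathrm e^{\pm i\lambda}$. So on both domains $\mathbf r_j=O_*(\varepsilon^2)$ and $V=O_*(\varepsilon^4)$. A Poisson bracket costs a factor $O_*(\varepsilon^{-1})$. By the second domain, the harmonics in $\lambda$ of order $|l_1|+|l_2|\ge K$ gain a factor $O(\delta^K)$ on a strip of fixed width.

*Step 1: the mean longitudes.* We remove the harmonics with $0<|l_1|+|l_2|<K$ by solving the homological equation of $\sum h_j$. The divisors are at least $c\varepsilon^{-3}$; in case b) this is a condition on $\mathcal I$. The first $\chi$ is $O_*(\varepsilon^7)$. The bracket $\{\chi,H_0\}$ has the same harmonics in $\lambda$ as $\chi$, and the other new terms are $O_*(\varepsilon^{10})$. Each repetition gains a factor $O_*(\varepsilon^3)$. So these harmonics become $O(\delta^K)$, while the mean and the higher harmonics change by $O_*(\varepsilon^{10})$.

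All later transformations commute with the translations of $\lambda$. They act on each harmonic in $\lambda$ separately, by composition.

*Step 2: the angles of the parent.* We average the $\lambda$-independent part of the perturbation over $\theta$, or over the mean anomaly for a Kepler parent. We use the constant frequency $\nabla h_0(0)$. The first $\chi$ is $O_*(\varepsilon^4)$. The error $(\nabla h_0(J)-\nabla h_0(0))\cdot\partial_\theta\chi$ has zero mean and gains a factor $O(\delta^3)$. The other new terms gain $O_*(\varepsilon^3)$. After $K$ repetitions the oscillating part is $O(\delta^K)$, and the mean has changed by $O_*(\varepsilon^7)$.

The mean of the Hessian of $U_j$ is invariant under rotations about the vertical, up to $O(\delta^K)$. For a Kepler parent this is an exact classical identity. Otherwise the parent's angular momentum, which commutes with $H_0$, is a function of $J$ up to $O(|J|^{K+2})$. Rotations therefore act as translations of $\theta$ to the required accuracy.

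This Hessian is traceless, so its mean is $\frac12t_j(J)\,\mathrm{diag}(1,1,-2)$, and $t_j>0$ by (i). For a Kepler parent $t_j$ is proportional to $L_0^{-3}G_0^{-3}$.

*Step 3: the quadrupolar terms.* We apply the normalization (2.3) to each binary. Up to $O(\delta^K)$, the Hamiltonian becomes
$$h_0+\sum h_j+h_{\rm sec}+O_*(\varepsilon^5),\qquad h_{\rm sec}=-\tfrac18\sum\bar m_jt_ja_j^2\,\mathcal K(\Gamma_j/L_j,Z_j/L_j).$$
By the first domain, we may truncate the term $O_*(\varepsilon^5)$ at degree $K$ in $\zeta,\eta$ and their conjugates.

*Step 4: the secular angles.* We remove the angles $\varpi_j,\Omega_j$ using $h_{\rm sec}$. For a Kepler parent, rotation invariance then removes its pericentre too. We truncate each Lie series, so only finitely many harmonics $l$ occur. The divisors are
$$\varepsilon^3\big(d_l(\nu,J)+\delta^2d_l'(\gamma,\nu,J)+O(\delta^4)\big).$$
Here $\varepsilon^3d_l$ is an integer combination of the numbers $3t_j/(4n_j)$. By Lemma 2.3 a), $d'_l$ is a nonzero linear form in $\gamma$.

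In case b), choose $\mathcal I$ small and such that each $d_l$ is either identically zero or bounded away from zero. In case a) this holds automatically. In case c), each $d_l$ is either $O(\delta^3)$ or bounded away from zero. Choose $\mathcal B$ away from the zeros of the $d_l'$. Then all divisors are at least $c\varepsilon^3\delta^2$. The first $\chi$ is $O_*(\varepsilon^2)$, and each repetition gains $O_*(\varepsilon)$.

We arrive at $|f|=O(\delta^K)$ and $h=h_0+\sum h_j+h_{\rm sec}+O_*(\varepsilon^5)$. In the normalized actions, the Hessian of $h_0+\sum h_j$ has a bounded inverse in the variables on which this function depends. The rest of $h''$ is $O(\varepsilon^4)$. By Lemma 2.3 a), the Hessian of $\varepsilon^{-4}h_{\rm sec}$ in the remaining variables has a bounded inverse. Hence $(h'')^{-1}=O(\varepsilon^{-4})$.

Finally, the maps of Proposition 2.2 and of Steps 2 and 4 are $O_*(\varepsilon)$-close to the identity, and $V_{12}=O_*(\varepsilon^8)$. With Step 1 this proves the last assertion. $\Box$

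**Lemma 5.3** *A parent torus exists for any number of bodies, at least two, with any positive masses and any two of them marked.*

*Proof.* We argue by induction, splitting a marked body and marking one of its two parts. Take $K$ large in Lemma 5.2 a). Kolmogorov's theorem [5], whose smallness condition is polynomial in the quantities in (A), gives an analytic Diophantine torus with nondegenerate twist within $O(\varepsilon^{10})$ of a flat one. Property (i) is clear.

The new relative position is $R+c\,\mathbf r_1$ with $c\ne0$. For small $\varepsilon$, its spectrum contains any given finite part of the spectrum of $R$. Its $\lambda_1$-dependent part is that of $c\,\mathbf r_1$, up to $O_*(\varepsilon^3)$. So the spectrum also contains $\lambda_1$, $2\lambda_1-\varpi_1$ and $\lambda_1-\Omega_1$, whose coefficients have orders $\varepsilon^2$, $\varepsilon^2\delta$ and $\varepsilon^2\delta$. This proves (ii). $\Box$

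Now let $N\ge4$. Take a parent torus for the masses $m_1+m_2,m_3,\dots,m_{N-2},m_{N-1}+m_N$, with the first and last bodies marked, and split both. Apply Lemma 5.2 b) with $\alpha K>5c_0$. As initial cell we take one with small $\varepsilon$, with $J=0$, and with $\gamma,\nu$ at the centres of $\mathcal B,\mathcal I$.

Let $\partial,\bar\partial$ be the horizontal complex derivatives. Let $\phi$ be the longitude of $R$ and $b$ the squared sine of its latitude. On the parent torus define
$$A_0=(\partial\bar\partial)^2|R|^{-1}=\frac{3(3-30b+35b^2)}{16|R|^5},\qquad A_2=\partial^3\bar\partial|R|^{-1}=\frac{15(1-b)(1-7b)\,\mathrm e^{-2i\phi}}{16|R|^5}. \tag{5.2}$$
We identify integer vectors with combinations of angles. Let $\mathcal S$ consist of
$$m\cdot\theta,\quad m\cdot\theta+2(\varpi_1-\Omega_1),\quad m\cdot\theta-2(\varpi_2-\Omega_2),\quad m'\cdot\theta+2\varpi_1,\quad -m'\cdot\theta-2\varpi_2,$$
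with $m$ in the spectrum of $A_0$ and $m'$ in that of $A_2$.

**Lemma 5.4** *Let $\mathbf s\in\mathcal S$, $\omega_0\in\mathcal W$, and $k=q\ell_1-p\ell_2+\mathbf s$, where $p,q$ are coprime and large and $|k\cdot\omega_0|\le1$. Then $k$ is fragile.*

*Proof.* The equation $k\cdot\nabla h=0$ reads $\nu=p/q+O_*(\varepsilon^3)$, with the same bound for the derivative of the error in $\nu$. Since $p/q$ is close to the centre of $\mathcal I$, it determines $\nu$ as a function of the other variables. Start at the frequency $\pi_k\omega_0$. Move $J$ to $0$, move $\gamma$ to the centre of a ball given by Lemma 5.2 c) inside the middle of $\mathcal B$, and then let $\varepsilon$ decrease. Condition (A) holds along this path.

Put $K=p+q$ and use the second system of coordinates, given by Lemma 5.2 c). On harmonic functions,
$$(\mathbf r\cdot\nabla)^2=2(|\mathbf r|^2-3z^2)\,\partial\bar\partial+\big(\xi^2\partial^2+2\xi z\,\partial\partial_z+\text{complex conjugate}\big).$$
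The five terms have different weights under rotation of $\mathbf r$. So the $k$-th coefficient of the leading part of $V_{12}$ is a single product. Its factors are two coefficients from Lemma 2.3 b), or their conjugates, and a coefficient of $A_0$, $A_2$ or $\bar A_2$ which is nonzero at $J=0$. Consequently, as $\varepsilon\to0$ with $k$ fixed,
$$|f_k|\ge c\,\varepsilon^8\delta^K,\qquad |f|\le C\delta^K.$$

Suppose a cell far along the path contained an intact frequency. The two systems of coordinates differ there by $O_*(\varepsilon)$ in $J,\nu$, and by $O(\delta^2)$ in $\gamma$ and the angles. So the corresponding torus lies in the domain of the second system. By Cauchy's estimates it satisfies the hypotheses of Lemma 3.4. This gives $\varepsilon^8\delta^K\le C\varepsilon^{-c}\delta^{2K}$, with the exponent $c$ independent of $K$. For large $K$, this fails as $\varepsilon\to0$. $\Box$

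## 6. The resonances of three bodies

For three bodies the path will change one mass. Choose units with $m_1=1-\mu$, $m_2=\mu$, $m_3=r\mu$, and divide the momenta and the Hamiltonian by $\mu$. The binary $m_1,m_2$ has index $1$. The parent is the outer Kepler orbit, which now has index $2$ and is also described by Poincaré variables. Then $H=h_1+h_2+\mu V$, with
$$V=-r(1-\mu)\sum_{m\ge2}\big((1-\mu)^{m-1}-(-\mu)^{m-1}\big)\frac{|\mathbf r_1|^m}{|\mathbf r_2|^{m+1}}P_m(\cos\Psi), \tag{6.1}$$
where $\Psi$ is the angle between $\mathbf r_1$ and $\mathbf r_2$. Everything, including the map of Proposition 2.2, is analytic at $\mu=0$.

Put $w_j=e_j\mathrm e^{i\varpi_j}$, and let $\iota$ be the mutual inclination. By the Laplace–Lagrange theory [20], the quadratic part of the mean of $V$ over $\lambda_1,\lambda_2$ is
$$-A(|w_1|^2+|w_2|^2-\iota^2)+2A'\,\mathrm{Re}\,w_1\bar w_2,\qquad A\asymp a_1^2/a_2^3,\quad A'=O(a_1^3/a_2^4).$$
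For $\mu=0$ we have $0<A'<A$, and $A'/A$ depends only on $a_1/a_2$. The two eccentricity modes have directions $(w_1,w_2)=(1,t)$, where
$$L_1(A-A'/t)=L_2(A-A't). \tag{6.2}$$
Their frequencies satisfy $\sigma_1+\sigma_2=2A(L_1^{-1}+L_2^{-1})$ and $\sigma_1\sigma_2=4(A^2-A'^2)/(L_1L_2)$. The inclination mode has frequency $\sigma_3=-\sigma_1-\sigma_2$ (see [1]). We denote the angles of the modes by $g_1,\dots,g_d$.

**Lemma 6.1** *There is a countable set of values of $r$ outside which the following holds. Every $\mu_1\in(0,1)$ is the central parameter of an initial cell for which the vectors*
$$k=p\lambda_2-q\lambda_1-(p-q)g_j,\qquad 1\le j\le d,$$
*are fragile whenever $p,q$ are odd, coprime and large, and $|k\cdot\omega_0|\le1$ for some $\omega_0\in\mathcal W$.*

*Proof. The first normal form.* Take $L_2\asymp1$ and $L_1\asymp\varepsilon$, where $\varepsilon$ is now a small constant. Put $\delta=\varepsilon^2\sqrt\mu$, and let the modes have amplitudes $\asymp\delta$. Fix $K>3c_0$. The estimates that follow are uniform for $0<\mu\le\mu_1$.

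Remove the harmonics $l\cdot\lambda$ with $l\ne0$ and $|l_1+l_2|<K$. For small $\varepsilon$ their divisors are bounded below, and each Lie transformation gains $O(\mu\varepsilon^3)$. The mean of $V$ changes by $O(\mu\varepsilon^7)$. By rotation invariance, the other harmonics have degree at least $K$ in the eccentricities and the inclination.

Next diagonalize the quadratic part of the mean, and put the mean in Birkhoff normal form up to degree $2K$. Only harmonics $l\cdot g$ with $\sum l_j=0$ and $l_3$ even occur; in the plane $l_3=0$. Apart from the factor $\mu$, their divisors are
$$(l_1-l_3)\sigma_1+(l_2-l_3)\sigma_2+O(\mu\varepsilon^6),\qquad\sigma_1\asymp\varepsilon^3,\quad\sigma_2\asymp\varepsilon^4. \tag{6.3}$$
These are at least $c\varepsilon^4$. So the transformations are close to the identity for amplitudes up to $\varepsilon$, and the remainder is $O((\delta/\varepsilon)^{2K})=O(\delta^K)$.

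The terms of the normal form of degree at most four are those of $h_{\rm sec}$ for a Kepler parent, up to a relative error $O(\varepsilon)$. The higher terms change its Hessian by a relative amount $O(\delta^2/\varepsilon^2)$. Lemma 2.3 a) gives $(h'')^{-1}=O(\mu^{-1}\varepsilon^{-4})$. Thus (A) holds with $\kappa=\delta^{-3}$, and we choose an initial cell at $\mu_1$.

*The path.* The equation $k\cdot\nabla h=0$ reads $qn_1/(pn_2)=1+O(\varepsilon^3)$, and it determines $L_1$. We let $\mu\to0$, keeping $L_2$ and the ratios of the amplitudes to $\delta$ fixed. Then $a_1/a_2\to(q/p)^{2/3}$ and $L_1/L_2\to(q/p)^{1/3}/r$.

*The second normal form.* Near this limit repeat the construction with $K=p-q$, using $\mu$ as the small parameter. The divisors $l\cdot(n_1,n_2)$ with $l\ne0$ and $|l_1+l_2|<K$ are bounded below, because $p,q$ are coprime. The limit of $\sigma_1/\sigma_2$ is irrational except for countably many $r$, and then the divisors (6.3) do not vanish. We get $|f|=O(\delta^K)$. The two systems of coordinates differ by $o(\delta)$ in the modes and by $o(1)$ in $L,\lambda$.

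The coefficient of $\mathrm e^{i(p\lambda_2-q\lambda_1)}$ in $f$ is $\mu(\mathcal P+O(\delta^{K+1}))$. Here $\mathcal P$ is the form of degree $K$ in $\bar w_1,\bar w_2,\bar\eta$ given by (6.1) at $\mu=0$. We show that $\mathcal P$ vanishes on none of the modes.

By (2.4), the coefficient of $\bar w_2^K$ is a nonzero multiple of a sum, with positive weights, of the coefficients of $t^K$ in the series $\mathrm e^{q\Theta}(1-\Theta)^{-m-1-q}$, $m=q,q+2,\dots$. These coefficients are all positive. So $\mathcal P$ has only finitely many zero directions in the plane $\eta=0$. Each of them satisfies (6.2) for at most one value of $r$, which we exclude.

For circular orbits,
$$\cos\Psi=\cos^2\tfrac\iota2\,\cos(\lambda_1-\lambda_2)+\sin^2\tfrac\iota2\,\cos(\lambda_1+\lambda_2-2\Omega).$$
As $K$ is even, the coefficient of $\bar\eta^K$ is a nonzero multiple of a Fourier coefficient of $|a_2-a_1\mathrm e^{i\phi}|^{-K-1}$. All of these are positive.

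Thus $|f_k|\ge c\,\delta^{K+2}$. As in Lemma 5.4, Lemma 3.4 shows that for large $K$ the cells far along the path contain no intact frequency. The excluded values of $r$ depend only on $p,q$, so they form a countable set. $\Box$

## 7. Nonexistence of additional smooth first integrals

**Theorem 7.1** *Let $d=2$ or $3$, and consider one of the following cases.*

*a) $N\ge4$, with arbitrary positive masses.*

*b) $N=3$, with $m_3/m_2$ outside a certain countable set, and $m_1/m_2$ outside a countable set depending on $m_3/m_2$.*

*Then there is a family of invariant tori, whose union has positive measure in $\mathcal M$, with the following property. Every first integral of class $C^2$ defined near one of these tori is classical at all points of that torus.*

*Proof.* We first work in $\mathcal M'$. Take $\omega_0$ as in Proposition 4.3. We claim that the vectors $\beta=\beta_F$ form a space of dimension at most two.

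*Case a).* The frequencies $\omega',\omega''$ of $\ell_1,\ell_2$ have an irrational ratio. The numbers $q\omega'-p\omega''$, with $p,q$ large and coprime, are dense in $\mathbb R$. Indeed, let $p'/q'$ and $p''/q''$ be consecutive convergents of $\omega'/\omega''$. The vectors $(q',p')+j(q'',p'')$, $j\ge0$, are primitive. Their values form a progression which starts near $0$ and has an arbitrarily small step of either sign.

So for every $\mathbf s\in\mathcal S$ there is a sequence $k=q\ell_1-p\ell_2+\mathbf s$ with $k\cdot\omega_0\to0$. By Lemma 5.4 and Proposition 4.3, $k\cdot\beta\to0$. Dividing by $q$, we see that $(\ell_1\cdot\beta,\ell_2\cdot\beta)$ is proportional to $(\omega',\omega'')$. After subtracting a multiple of $\beta_H=\omega_0$, we may assume that it vanishes. Then $\mathbf s\cdot\beta=0$ for all $\mathbf s\in\mathcal S$, that is,
$$\partial_\beta A_0=0,\qquad \beta_{\Omega_j}=\beta_{\varpi_j},\qquad \partial_\beta A_2=-2i\beta_{\varpi_j}A_2\qquad(j=1,2).$$

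Suppose in addition that $\beta_{\varpi_1}=0$. Then all components of $\beta$ along the binaries vanish, and $A_0,A_2$ are constant along $\beta$. By (5.2) and (i), their values determine $R$ up to finitely many choices. Hence $\partial_\beta R=0$, and $\beta=0$ by (ii). This proves the claim.

*Case b).* Take $r$ as in Lemma 6.1. Countably many initial cells cover $0<\mu<1$, and Proposition 4.3 excludes countably many $\mu$ in each. For $1\le j\le d$ the number
$$\nu_j=\frac{(\lambda_1-g_j)\cdot\omega_0}{(\lambda_2-g_j)\cdot\omega_0}$$
is irrational. Among two consecutive convergents of $\nu_j$ and their mediant, one has odd numerator and odd denominator. So there is a sequence of vectors from Lemma 6.1 with $k\cdot\omega_0\to0$. Proposition 4.3 gives
$$\beta_{\lambda_1}-\beta_{g_j}=\nu_j(\beta_{\lambda_2}-\beta_{g_j}).$$
Since $\nu_j\ne1$, the vector $\beta$ is determined by $\beta_{\lambda_1},\beta_{\lambda_2}$. This proves the claim.

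Let $C_z$ be the vertical component of $\mathbf C$. The vector $\beta_{C_z}$ is nonzero and generates a periodic flow, so it is independent of the nonresonant vector $\beta_H$. Every $\beta_F$ is therefore a combination of these two. By Lemma 3.3 a), $dF$ is the same combination of $dH$ and $dC_z$ on the tangent space of $\mathcal M'$, at every point of $\mathcal T(\omega_0)$. These tori fill a set of positive measure in $\mathcal M'$. This settles $d=2$.

For $d=3$, the manifold $\mathcal M'$ is cut out by the horizontal components of $\mathbf C$. So a first integral near the torus in $\mathcal M$ is classical on it. The same holds for the images of the tori under all rotations, and these fill a set of positive measure in $\mathcal M$. $\Box$

**Theorem 7.2** *In the cases of Theorem 7.1, the $N$-body problem has no $C^2$ first integral which is independent of $H$ and $\mathbf C$ almost everywhere. In particular, it is not Liouville integrable with integrals of class $C^2$. Moreover, no negative energy level carries a $C^2$ first integral independent of $\mathbf C$ almost everywhere on that level.*

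*Proof.* The first assertion follows from Theorem 7.1. On our tori at most two integrals are independent in the plane, and at most four in space. Liouville integrability requires $d(N-1)$ of them, which is more.

An integral on a negative energy level extends to $\{H<0\}$ by the Newtonian scaling. Bounded motions have negative energy, so the extension is classical on a set of positive measure. This set is invariant under scaling. Hence it meets the given level in a set of positive measure. $\Box$

## 8. Final remarks

The space $\mathcal M$ is connected, and an analytic form which vanishes on a set of positive measure vanishes identically. So, in the cases of Theorem 7.1, every real analytic first integral on $\mathcal M$ is functionally dependent on $H$ and $\mathbf C$ everywhere. The tori also give a local obstruction: no invariant open set which meets one of them admits an additional integral independent of the classical ones at every point.

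For three bodies the proof does not identify the exceptional masses. It therefore says nothing about a prescribed triple, such as three equal masses. With four or more bodies, two binaries can shrink while remaining in the same resonance. With three bodies, a resonance between the mean motions essentially fixes the ratio of the semi-major axes, so a mass has to vary. We do not know how to remove this exception, or how to replace $C^2$ by $C^1$.
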